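\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ol}{\overline}
\newcommand{\ti}{\tilde}
\newcommand{\spr}[2]{\langle #1 , #2 \rangle}
\newcommand{\E}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Almost everywhere continuity of the Lyapunov exponent]
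{Almost everywhere continuity of the Lyapunov exponent for smooth quasi-periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider one-frequency Schr\"odinger operators with a Diophantine frequency and an arbitrary $C^\infty$ potential. We prove that the energies at which the Lyapunov exponent is discontinuous form a set of Hausdorff dimension zero. It follows that the absolutely continuous spectrum has measure at most $4$, which answers a question of Gan and Kr\"uger for these operators. We also prove that, where the Lyapunov exponent is positive, a H\"older bound on the density of states at one energy implies a uniform H\"older bound for all nearby energies and potentials.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the Lyapunov exponent $L(E)$ of a smooth one-frequency Schr\"odinger operator with Diophantine frequency is continuous outside a zero-dimensional set of energies. One reason to ask for such a result is a problem of Gan and Kr\"uger \cite{gk}. For an ergodic Schr\"odinger operator on $\ell^2(\Z)$, let
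\be
 \mathcal{Z} = \{E:\quad L(E) = 0\}.
\ee
Deift and Simon \cite{deisi} proved that $|\mathcal{Z}| \leq 4$, and Kotani theory \cite{sikot} identifies the almost sure absolutely continuous spectrum $\sigma_{\mathrm{ac}}$ with the essential closure of $\mathcal{Z}$. Gan and Kr\"uger asked whether
\be\label{eq:question}
 |\sigma_{\mathrm{ac}}| \leq 4.
\ee
Every point of $\ol{\mathcal{Z}} \setminus \mathcal{Z}$ is a discontinuity of $L$, so \eqref{eq:question} holds as soon as $L$ is continuous almost everywhere. They showed that this route is closed for limit-periodic potentials, where the discontinuities can have positive measure. We will see that smooth quasi-periodic potentials behave in the opposite way.

To state the result, let $\T = \R/\Z$. Throughout the paper $\alpha$ is Diophantine, that is, there are $\kappa > 0$ and $\tau \geq 1$ with
\be\label{eq:dioph}
 \dist(j\alpha, \Z) \geq \kappa |j|^{-\tau}, \qquad j \in \Z\setminus\{0\}.
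\ee
Functions in $C^k(\T)$ are real valued. For $v \in C^0(\T)$ and $x \in \T$, put
\be
 (H_{v,x}\psi)(j) = \psi(j+1) + \psi(j-1) + v(x + j\alpha)\psi(j).
\ee
The transfer matrices and the Lyapunov exponent are
\be
 A_n(E,v,x) = \begin{pmatrix} E - v(x+n\alpha) & -1 \\ 1 & 0\end{pmatrix}
 \cdots \begin{pmatrix} E - v(x+\alpha) & -1 \\ 1 & 0\end{pmatrix}
\ee
and
\be\label{eq:defL}
 L(E,v) = \inf_{n \geq 1} \frac{1}{n} \int_{\T} \log\|A_n(E,v,x)\| dx.
\ee
We will prove

\begin{theorem}\label{thm:main}
 Let $\alpha$ be Diophantine and $v \in C^\infty(\T)$. There is a set $\mathcal{E}_v \subseteq \R$ of Hausdorff dimension zero such that, for every $E_0 \notin \mathcal{E}_v$, the function
 $$
  L: \R \times C^\infty(\T) \to [0,\infty)
 $$
 is continuous at $(E_0, v)$. If moreover $L(E_0,v) > 0$, then $L$ is positive and H\"older continuous on a neighborhood of $(E_0,v)$.
\end{theorem}

There is no assumption on the size of $v$, on its critical points, or on the growth of its derivatives, and no Diophantine frequency is excluded. The theorem gives \eqref{eq:question} for these operators.

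\begin{corollary}\label{cor:ac}
 Let $\alpha$ be Diophantine and $v \in C^\infty(\T)$. Then $\ol{\mathcal{Z}} \setminus \mathcal{Z}$ has Hausdorff dimension zero, and for every $x \in \T$
 $$
  |\sigma_{\mathrm{ac}}(H_{v,x})| = |\mathcal{Z}| \leq 4.
 $$
\end{corollary}

\begin{proof}
 Theorem~\ref{thm:main} gives $\ol{\mathcal{Z}} \setminus \mathcal{Z} \subseteq \mathcal{E}_v$. The set $\sigma_{\mathrm{ac}}(H_{v,x})$ does not depend on $x$ by \cite{ls}, so it is the essential closure of $\mathcal{Z}$ for every $x$. This set lies in $\ol{\mathcal{Z}}$ and contains almost every point of $\mathcal{Z}$. Its measure is therefore $|\mathcal{Z}|$, which is at most $4$ by \cite{deisi}.
\end{proof}

Let us compare Theorem~\ref{thm:main} with what is known. For analytic $v$, the Lyapunov exponent is continuous by Bourgain and Jitomirskaya \cite{bj}, and H\"older continuity in the region $L > 0$ goes back to Goldstein and Schlag \cite{gs1}. Continuity extends to Gevrey classes of index less than $2$, see Klein \cite{klein} and Cheng, Ge, You, and Zhou \cite{cgyz}. For less regular $v$, it has been obtained under additional hypotheses: at large coupling for Gevrey potentials with a transversality condition \cite{klein} and for $C^2$ potentials of cosine type \cite{wz}, and in the almost reducible regime \cite{ccyz}.

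Continuity at every energy is false for smooth potentials. Wang and You showed that $L$ can be discontinuous as a function of $v \in C^\infty(\T)$ \cite{wy1}, and that its positivity is not an open condition \cite{wy2}. Recently, Xu and Zhang \cite{xz} constructed, for every Diophantine $\alpha$, a Gevrey potential for which $E \mapsto L(E,v)$ has a discontinuity. Thus the set $\mathcal{E}_v$ cannot be omitted. Theorem~\ref{thm:main} says that, for any given smooth potential, all three phenomena are confined to a zero-dimensional set of energies.

\bigskip

The set $\mathcal{E}_v$ is described explicitly by the density of states. We explain this in the next section, where we state the stability theorem from which Theorem~\ref{thm:main} follows.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The density of states and further results}

We first collect some standard facts; see Chapter~5 of \cite{tjac} for background. The density of states measure of $v \in C^0(\T)$ is the probability measure
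\be
 \nu_v(B) = \int_{\T} \|\chi_B(H_{v,x}) \delta_0\|^2 dx.
\ee
It determines the Lyapunov exponent through Thouless' formula
\be\label{eq:thouless}
 L(E,v) = \int \log|t - E| d\nu_v(t).
\ee
It is also the weak limit of the normalized eigenvalue counting measures of finite boxes. So if $\|w - v\|_\infty \leq \delta$, the min-max principle gives
\be\label{eq:minmax}
 \nu_w([-\eta,\eta]) \leq \nu_v([-\eta-\delta, \eta+\delta]),\qquad
 \left|\int \phi\, d\nu_w - \int \phi\, d\nu_v\right| \leq \delta\, \mathrm{Lip}(\phi).
\ee
Finally, given $E$, $v$, and $\eps > 0$, there are $C, \delta > 0$ such that
\be\label{eq:upper}
 \|A_n(E,w,x)\| \leq C \E^{(L(E,v) + \eps) n}
 \quad\text{for all $n \geq 1$, $x \in \T$, and $\|w - v\|_\infty \leq \delta$.}
\ee
For $w = v$ this follows from unique ergodicity \cite{fur}. The bound for one large $n$ persists for nearby $w$, and submultiplicativity gives \eqref{eq:upper}.

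\bigskip

Our second result is

\begin{theorem}\label{thm:stab}
 Let $\alpha$ be Diophantine and $v \in C^\infty(\T)$. Assume that $L(E_0,v) > 0$ and that, for some $C_0 \geq 1$ and $s_0 \in (0,1]$,
 \be\label{eq:pointwise}
  \nu_v([E_0 - \eta, E_0 + \eta]) \leq C_0 \eta^{s_0}, \qquad \eta > 0.
 \ee
 Then there are an integer $k$ and $C, s, \delta > 0$ with the following property. For all $(E,w)$ and $(E',w')$ in the set
 $$
  \{(E,w) \in \R \times C^k(\T):\quad |E - E_0| < \delta,\ \|w - v\|_{C^k} < \delta\}
 $$
 and all $\eta > 0$, we have
 \be\label{eq:uniform}
  \nu_w([E - \eta, E + \eta]) \leq C \eta^s
 \ee
 and
 \be\label{eq:holderL}
  |L(E,w) - L(E',w')| \leq C \big(|E - E'| + \|w - w'\|_\infty\big)^{s/2}.
 \ee
\end{theorem}

The hypothesis \eqref{eq:pointwise} is clearly necessary for \eqref{eq:uniform}. It concerns a single energy, and any finite measure satisfies such a bound outside a zero-dimensional set. This is why Theorem~\ref{thm:main} needs no assumption on the shape of $v$.

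\begin{remark}
 The number $k$ of derivatives depends on $E_0$, so we do use that $v$ is infinitely differentiable. We do not decide here whether Corollary~\ref{cor:ac} holds for finitely differentiable potentials or for Liouville frequencies.
\end{remark}

The proof of Theorem~\ref{thm:stab} is an induction on scales. At scale $N$ we replace the potential by a trigonometric polynomial, and we count the zeros of a determinant of size $N$ in a very thin strip of complex phases. A H\"older bound on the density of states allows us to find a strip on whose boundary the resolvent is polynomially bounded in terms of the width. Such a bound survives the passage to the next trigonometric polynomial, and it shows that the number of zeros per site essentially cannot increase. A bound on this number gives back a H\"older bound at smaller scales. The new H\"older exponent depends only on the number of zeros and not on the old exponent, so the induction closes.

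Several ingredients come from earlier work. Scale-dependent Fourier truncation was used by Klein \cite{klein}. For analytic potentials, counting zeros of determinants and averaging over shifts of the box in order to estimate the density of states is due to Goldstein and Schlag \cite{gs2}. Han and Schlag \cite{hs1, hs2} related the number of zeros and the H\"older exponent to Avila's acceleration \cite{av}, and our zero count is a substitute for the acceleration. The identity \eqref{eq:identity} takes the place of the avalanche principle of \cite{gs1}, and the use of Taylor polynomials in Lemma~\ref{lem:cover} follows Yomdin \cite{yom}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{thm:main}}

In this section we assume Theorem~\ref{thm:stab}. The exceptional set is given by

\begin{definition}
 $\mathcal{E}_v$ is the set of $E \in \R$ such that for every $s > 0$
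 $$
  \limsup_{\eta \downarrow 0} \eta^{-s} \nu_v([E - \eta, E + \eta]) = \infty.
 $$
\end{definition}

\begin{lemma}
 $\mathcal{E}_v$ has Hausdorff dimension zero.
\end{lemma}

\begin{proof}
 Fix $s, \eta_0 > 0$. Every $E \in \mathcal{E}_v$ is the center of a closed interval $I$ of some radius $\eta < \eta_0$ with $\nu_v(I) \geq \eta^s$. By Vitali's covering lemma, there are disjoint intervals $I_j$ of this kind, of radii $\eta_j$, whose fivefold dilates cover $\mathcal{E}_v$. We have
 $$
  \sum_j (10 \eta_j)^s \leq 10^s \sum_j \nu_v(I_j) \leq 10^s.
 $$
 So the $s$-dimensional Hausdorff measure of $\mathcal{E}_v$ is finite for every $s > 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 By \eqref{eq:defL}, $L$ is nonnegative and upper semicontinuous. Hence it is continuous at $(E_0,v)$ if $L(E_0,v) = 0$. If $L(E_0,v) > 0$ and $E_0 \notin \mathcal{E}_v$, then \eqref{eq:pointwise} holds, and the remaining claims follow from \eqref{eq:holderL}.
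\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{thm:stab}}

The energy can be absorbed into the potential. After halving $\delta$ at the end, we may therefore assume that $E_0 = E = E' = 0$. Write
\be
 \gamma = L(0,v) > 0, \qquad \eps = \frac{\gamma}{20}.
\ee

For a $1$-periodic function $f$ and a real or complex $z$, let $T_n(f,z)$ be the $n \times n$ matrix
\be
 T_n(f,z) = \Delta_n + \mathrm{diag}\big(f(z + j\alpha)\big)_{j=1}^{n} + i \Pi,
 \qquad \Pi \psi = \psi(1) \delta_1 + \psi(n) \delta_n.
\ee
Here $\Delta_n$ has ones next to the diagonal and zeros elsewhere. The absorbing term $i\Pi$ prevents resonances caused by the boundary of the box. Put
$$
 F_n(f,z) = \det T_n(f,z).
$$
The usual recursion for tridiagonal determinants gives
\be\label{eq:Ftransfer}
 F_n(f,z) = \begin{pmatrix} 1 & i \end{pmatrix} R_n \cdots R_1 \begin{pmatrix} 1 \\ -i \end{pmatrix},
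 \qquad R_j = \begin{pmatrix} f(z + j\alpha) & -1 \\ 1 & 0 \end{pmatrix}.
\ee
Conjugation by $\mathrm{diag}(1,-1)$ shows that $\|R_n \cdots R_1\| = \|A_n(0,f,z)\|$. If $f$ is a trigonometric polynomial, $Z_n(f,h)$ denotes the number of zeros of $F_n(f,\cdot)$ in the annulus $\{z \in \C/\Z : |\im z| < h\}$. Zeros are always counted with multiplicity.

The singular values of an $n \times n$ matrix $T$ are written $\mu_1(T) \leq \dots \leq \mu_n(T)$. Their product is $|\det T|$. A perturbation moves each of them by at most its norm, and it changes the number of those below a given level by at most its rank.

The argument involves parameters $s \in (0,1]$, $K \geq 1$, and $\Omega \geq 1$, which are chosen in Subsection~\ref{sub:initial}. Set
\be
 M = \left\lceil \frac{8}{s} \right\rceil, \qquad b = \frac{2(\tau+2)}{s}, \qquad k = \lceil 10 b \rceil + 14 M (M+2) + 2.
\ee
We consider potentials $w \in C^k(\T)$ with
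\be\label{eq:nbhd}
 \|w - v\|_{C^k} \leq 1, \qquad \|w - v\|_\infty \leq \delta_0.
\ee
Here $\delta_0 > 0$ is so small that \eqref{eq:upper} holds with $E = 0$ and $\delta = 2\delta_0$. It will be decreased once more in Lemma~\ref{lem:lower}. The constants $C$ below depend only on $\alpha$, $v$, $s$, and $K$. All lemmas are stated for $w$ satisfying \eqref{eq:nbhd} and for $N$ large in terms of the same data, and in Lemma~\ref{lem:improve} also in terms of $\Omega$. In particular, \emph{nothing depends on $w$}.

To a scale $N$ we attach the lengths
\be
 r = r_N = \E^{-\sqrt{N}}, \qquad y = y_N = r^{M+2},
\ee
and the trigonometric polynomial
$$
 w_N(z) = \sum_{|j| \leq r^{-1/2}} \hat{w}(j) \E^{2\pi i j z}.
$$
We have $|\hat{w}(j)| \leq C (1+|j|)^{-k}$, and $w_{2N}$ has degree at most $1/r$. By the choice of $k$, it follows that for large $N$
\be\label{eq:approx}
 \begin{aligned}
 |w - w_N| &\leq y^{7M} && \text{on } \R, \\
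 |w_N| + |w_N'| &\leq C && \text{on } |\im z| \leq r^{1/2}, \\
 |w_{2N} - w_N| &\leq y^{7M} && \text{on } |\im z| \leq r.
 \end{aligned}
\ee

We will find $N_0$ such that, for every $w$ close enough to $v$ in $C^k(\T)$, the following properties hold at all scales $N = N_0, 2N_0, 4N_0, \dots$
\begin{enumerate}
 \item[(i)] $\nu_w([-\eta,\eta]) \leq K \eta^s$ for all $\eta \geq y_N^{4M}$.
 \item[(ii)] There is a height $h_N \in [y_N, 2y_N]$ such that
 $$
  \mu_1(T_n(w_N,z)) \geq y_N^{M+1} \quad \text{for $|\im z| = h_N$ and $2 \leq n \leq 2N$.}
 $$
 \item[(iii)] $Z_N(w_N,h_N) \leq \Omega N$.
\end{enumerate}

Let us first check that this proves Theorem~\ref{thm:stab}. Since $y_N \to 0$, property (i) gives \eqref{eq:uniform}. Let $\phi_\eta(t) = \log\max(|t|,\eta)$. By \eqref{eq:thouless},
$$
 0 \leq \int \phi_\eta\, d\nu_w - L(0,w) = \int_0^\eta \nu_w([-t,t]) \frac{dt}{t} \leq \frac{K}{s} \eta^s.
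$$
The function $\phi_\eta$ has Lipschitz constant $1/\eta$, so \eqref{eq:minmax} yields
$$
 |L(0,w) - L(0,w')| \leq \frac{K}{s} \eta^s + \frac{\|w - w'\|_\infty}{\eta}.
$$
The choice $\eta = \|w - w'\|_\infty^{1/2}$ gives \eqref{eq:holderL}.

In the first two subsections we show that (i) implies (ii). In the next two, we pass (iii) and (i) from scale $N$ to scale $2N$. The induction is started in the last subsection.

\subsection{Consequences of (i)}

Throughout this subsection we assume that (i) holds at scale $N$. Introduce the sets of resonant phases
\be
 B_n(\eta) = \{x \in \T:\quad \mu_1(T_n(w,x)) \leq \eta\}.
\ee

\begin{lemma}\label{lem:wegner}
 For $n \geq 2$ and $y^{4M} \leq \eta \leq 1$, we have $|B_n(\eta)| \leq 8 K n \eta^{s/2}$.
\end{lemma}

\begin{proof}
 Let $x \in B_n(\eta)$ and $T = T_n(w,x)$. Pick a unit vector $\psi$ with $\|T\psi\| \leq \eta$. Then
 $$
  |\psi(1)|^2 + |\psi(n)|^2 = |\im \spr{\psi}{T\psi}| \leq \eta.
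 $$
 Extending vectors by zero to all of $\Z$, we have
 \be\label{eq:extend}
  H_{w,x} \psi = T\psi - i \Pi \psi + \psi(1) \delta_0 + \psi(n) \delta_{n+1}.
 \ee
 Hence $\|H_{w,x}\psi\| \leq 3\sqrt{\eta}$. If $P$ is the spectral projection of $H_{w,x}$ on $[-6\sqrt{\eta}, 6\sqrt{\eta}]$, it follows that $\|(1-P)\psi\| \leq \frac12$, and so
 $$
  \sum_{j=1}^n \|P\delta_j\|^2 \geq \|P\psi\|^2 \geq \frac{3}{4}.
 $$
 The integral of the left side over $x \in \T$ is $n \nu_w([-6\sqrt{\eta}, 6\sqrt{\eta}]) \leq 6 K n \eta^{s/2}$.
\end{proof}

Since $Ms \geq 8$, we obtain in particular
\be\label{eq:small}
 |B_n(4\rho^M)| \leq 32 K N \rho^4 \leq \rho^2
 \quad \text{for $2 \leq n \leq 2N$ and $y \leq \rho \leq \frac{1}{N}$.}
\ee
The next lemma converts the measure estimate into a statement about every phase.

\begin{lemma}\label{lem:rank}
 For $1 \leq n \leq 2N$ and every $x \in \T$, at most $C n^{1/10}$ singular values of $T_n(w,x)$ are $\leq n^{-b}$.
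\end{lemma}

\begin{proof}
 By increasing $C$, we may assume that $n$ is large. Let $\eta = n^{-b}$, and let $m$ be the number of singular values in question. There is a space of dimension at least $m-2$ of vectors $\psi$ with $\psi(1) = \psi(n) = 0$ and $\|T_n(w,x)\psi\| \leq \eta\|\psi\|$. Shifting these vectors by $j$ sites, we see that $T_{2n}(w, x - j\alpha)$ has at least $m - 2$ singular values $\leq \eta$ for each $0 \leq j < n$.

 Let $g$ be the Fourier partial sum of $w$ of degree $D = \lceil n^{1/10} \rceil$. Then $\|w - g\|_\infty \leq C D^{1-k} \leq \eta$. Consider the Hermitian matrices
 $$
  Q(t) = T_{2n}(g,t)^* T_{2n}(g,t) - 9\eta^2, \qquad t \in \T.
 $$
 At $t = x - j\alpha$ there are at least $m-2$ negative eigenvalues, whereas $Q(t)$ is positive definite for $t \notin B_{2n}(4\eta)$.

 By \eqref{eq:dioph}, the $n$ arcs $[x - j\alpha, x - j\alpha + \kappa n^{-\tau})$, $0 \leq j < n$, are disjoint. None of them is contained in $B_{2n}(4\eta)$, because this set has measure at most $32 K n^{-\tau-1}$ by Lemma~\ref{lem:wegner}. So each of the lowest $m-2$ eigenvalues of $Q$ vanishes somewhere on each arc. The order of vanishing of $\det Q$ at a point is at least the dimension of the kernel there. Thus $\det Q$ has at least $n(m-2)$ zeros on $\T$. On the other hand, $\det Q$ is a nonzero trigonometric polynomial of degree at most $4nD$. We conclude that $m - 2 \leq 8D$.
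\end{proof}

We can now bound the determinant from below whenever the smallest singular value is not too small.

\begin{lemma}\label{lem:lower}
 If $\delta_0$ is small enough in terms of $\alpha$, $v$, $s$, and $K$, the following holds. Let $N^{3/4} \leq n \leq 2N$, $|\im z| \leq r$, and $\mu_1(T_n(w_N,z)) \geq y^{6M}$. Then
 $$
  |F_n(w_N,z)| \geq \E^{(\gamma - \eps) n}.
 $$
\end{lemma}

\begin{proof}
 Let $x = \re z$, $\mu_j = \mu_j(T_n(w,x))$, and $\mathcal{N}(t) = \#\{j : \mu_j \leq t\}$. For $n^{-b} \leq t \leq 1$, put $\ell = \lfloor t^{-1/b} \rfloor$ and cut $\{1,\dots,n\}$ into at most $2n/\ell$ intervals of length at most $\ell$. The matrix $T_n(w,x)$ differs from the direct sum of the corresponding matrices $T_{\ell'}(w,\cdot)$, $\ell' \leq \ell$, by a matrix of rank at most $4n/\ell$. Since $t \leq (\ell')^{-b}$, Lemma~\ref{lem:rank} applies to each block and gives
 $$
  \mathcal{N}(t) \leq C n \ell^{-9/10} \leq C n t^{c}, \qquad c = \frac{9}{10 b}.
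 $$
 Fix $t_0 \in (0,1)$ so small that $C t_0^c / c \leq \eps/4$. With $\phi_t = \log\max(|\cdot|,t)$ as before, we get
 $$
  \sum_{j} \phi_{n^{-b}}(\mu_j) = \sum_j \phi_{t_0}(\mu_j) - \int_{n^{-b}}^{t_0} \mathcal{N}(t) \frac{dt}{t}
  \geq \sum_j \phi_{t_0}(\mu_j) - \frac{\eps n}{4}.
 $$
 We require $\delta_0 \leq \eps t_0/4$. Then replacing $w$ by $v$ changes the last sum by at most $\eps n/4$.

 For each integer $p \geq 0$, unique ergodicity shows that
 $$
  \frac{1}{n} \tr \big(T_n(v,x)^* T_n(v,x)\big)^p = \frac{1}{n} \sum_{j=1}^n \spr{\delta_j}{H_{v,x}^{2p} \delta_j} + O\Big(\frac1n\Big)
  \to \int t^{2p} d\nu_v(t)
 $$
 uniformly in $x$. By the Weierstrass theorem, $\frac1n \sum_j \phi_{t_0}(\mu_j(T_n(v,x)))$ converges uniformly to $\int \phi_{t_0} d\nu_v$, which is at least $\gamma$ by \eqref{eq:thouless}. So for large $N$
 $$
  \sum_j \phi_{n^{-b}}(\mu_j) \geq \Big(\gamma - \frac{3\eps}{4}\Big) n.
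 $$

 Finally, let $\mu_j' = \mu_j(T_n(w_N,z))$. By \eqref{eq:approx}, $|\mu_j' - \mu_j| \leq Cr$. If $\mu_j > n^{-b}$, this gives $\mu_j' \geq (1 - \frac1n)\mu_j$. There are at most $C N^{1/10}$ other indices, and for them $\mu_j' \geq y^{6M} \geq \E^{-C\sqrt{N}}$. Hence
 $$
  \log|F_n(w_N,z)| = \sum_j \log \mu_j' \geq \Big(\gamma - \frac{3\eps}{4}\Big) n - C N^{3/5}.
 $$
 Since $n \geq N^{3/4}$, the last term is at most $\eps n/4$ in absolute value.
\end{proof}

\subsection{Ensuring (ii)}

We continue to assume (i) at scale $N$. The height $h_N$ has to avoid the zeros of the determinants. We first estimate the number of places where zeros can occur, and then the number of zeros at each place.

\begin{lemma}\label{lem:cover}
 For $2 \leq n \leq 2N$, the set $B_n(r^M)$ can be covered by at most $\E^{C \log^2 N}$ arcs of length $r$.
\end{lemma}

\begin{proof}
 Let $I$ be an arc of length $\rho \in [r, 1/N]$. We claim that $B_n(r^M) \cap I$ can be covered by $CN$ arcs of length $\rho^2$.

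 Let $\ti{T}(x)$ be the Taylor polynomial of degree $M$ of $T_n(w,x)$ at the center of $I$. On $I$, the error is at most $C\rho^{M+1} \leq \rho^M$. So the set $U = \{x \in I : \mu_1(\ti{T}(x)) < 3\rho^M\}$ satisfies
 $$
  B_n(r^M) \cap I \subseteq U \subseteq B_n(4\rho^M).
 $$
 By \eqref{eq:small}, every component of $U$ has length at most $\rho^2$. The boundary points of $U$ in the interior of $I$ are zeros of
 $$
  \det\big(\ti{T}(x)^* \ti{T}(x) - 9\rho^{2M}\big).
 $$
 This is a polynomial of degree at most $2Mn$, and it is positive on the nonempty set $I \setminus B_n(4\rho^M)$. Hence $U$ has at most $2Mn + 1$ components, which proves the claim.

 Choose the integer $J$ such that $\rho_0 = r^{2^{-J}}$ lies in $(N^{-2}, N^{-1}]$. Then $0 \leq J \leq \log N$. Cover $\T$ by $N^2$ arcs of length $\rho_0$ and apply the claim $J$ times. This leaves at most $N^2 (CN)^J$ arcs of length $r$.
\end{proof}

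\begin{lemma}\label{lem:local}
 Let $2 \leq n \leq 2N$ and $x \in \R$. Then $F_n(w_N,\cdot)$ has at most $C N^{1/10}$ zeros in the disk $|z - x| \leq 4r$. Moreover, there is a real $x_1$ with $|x_1 - x| \leq r$ and $|F_n(w_N,x_1)| \geq \E^{-C N^{3/2}}$.
\end{lemma}

\begin{proof}
 By \eqref{eq:small}, we can pick $x_1 \notin B_n(r^M)$ with $|x_1 - x| \leq r$. Let $\mu_j$ be the singular values of $T_n(w_N,x_1)$. By \eqref{eq:approx}, they are all at least $r^M/2$, which gives the second claim. By Lemma~\ref{lem:rank}, all but $CN^{1/10}$ of them are at least $n^{-b}/2$. For $|z - x_1| \leq \sqrt{r}$, it follows that
 $$
  \left|\frac{F_n(w_N,z)}{F_n(w_N,x_1)}\right| \leq \prod_{j=1}^n \left(1 + \frac{C\sqrt{r}}{\mu_j}\right) \leq 2 r^{-C N^{1/10}}.
 $$
 By Jensen's formula, the number of zeros in $|z - x_1| \leq 5r$ is at most the logarithm of the right side divided by $\log(r^{-1/2}/5)$.
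\end{proof}

\begin{proposition}\label{prop:height}
 If (i) holds at scale $N$, then so does (ii).
\end{proposition}

\begin{proof}
 Suppose that $F_n(w_N,\zeta) = 0$ and $|\im \zeta| \leq 3y$. By \eqref{eq:approx}, we have $\mu_1(T_n(w,\re\zeta)) \leq Cy \leq r^M$, so $\re \zeta \in B_n(r^M)$. By Lemmas~\ref{lem:cover} and \ref{lem:local}, the total number of such zeros in $\C/\Z$, for all $2 \leq n \leq 2N$ together, is at most $\E^{C\log^2 N}$. Hence there are $h \in [y,2y]$ and $\theta \in [\E^{-C\log^2 N}, 1]$ such that
 \be\label{eq:avoid}
  \big| |\im \zeta| - h \big| \geq \theta y
 \ee
 for every zero $\zeta$ of every $F_n(w_N,\cdot)$, $2 \leq n \leq 2N$. We show that $h_N = h$ works.

 Fix $n$ and $z_0 = x + ih$. The case $z_0 = x - ih$ is treated in the same way in the lower half plane. Write $T(z) = T_n(w_N,z)$. Let $\zeta_1, \dots, \zeta_m$ be the zeros of $\det T$ in $|z - x| < 3r$, so that $m \leq C N^{1/10}$. Factor
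 $$
  \det T(z) = G(z) \prod_{l=1}^m (z - \zeta_l).
 $$
 On the circle $|z - x| = 4r$, and therefore inside it, we have $|G| \leq C^n r^{-m} \leq \E^{CN}$. At the point $x_1$ of Lemma~\ref{lem:local}, we have $|G(x_1)| \geq \E^{-CN^{3/2}}$. Harnack's inequality for the nonnegative harmonic function $CN - \log|G|$ on $|z - x| < 3r$ gives
 \be\label{eq:Glower}
  |G(z)| \geq \E^{-C N^{3/2}}, \qquad |z - x| \leq r.
 \ee

 To remove the poles of $T^{-1}$, introduce
 $$
  p(z) = \prod_{l=1}^m \frac{z - \zeta_l}{z - \zeta_l^*}, \qquad \zeta_l^* = \re \zeta_l - i (|\im \zeta_l| + y).
 $$
 For $\im z \geq 0$, we have $|p(z)| \leq 1$ and $|z - \zeta_l^*| \geq y$. Since $|\zeta_l - \zeta_l^*| \leq 2|\im\zeta_l| + y$, we find from \eqref{eq:avoid} that
 $$
  |z_0 - \zeta_l^*| \leq 3|z_0 - \zeta_l| + 5y \leq \frac{8}{\theta} |z_0 - \zeta_l|.
 $$
 Therefore
 \be\label{eq:plower}
  |p(z_0)| \geq (\theta/8)^m \geq \exp(-C N^{1/10} \log^2 N) \geq r.
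 \ee

 The matrix function
 $$
  p(z) T(z)^{-1} = \frac{\adj T(z)}{G(z) \prod_l (z - \zeta_l^*)}
 $$
 is holomorphic near the closed half disk $D = \{|z - x| \leq r,\ \im z \geq 0\}$. So $u = \log\|p T^{-1}\|$ is subharmonic there, and \eqref{eq:Glower} shows that $u \leq N^2$ on $D$. At the points of the diameter outside $B_n(y^M)$, \eqref{eq:approx} gives the much better bound $u \leq \log(2y^{-M})$.

 Seen from $z_0$, the semicircle has harmonic measure at most $Cy/r$ in $D$. By comparison with the half plane and \eqref{eq:small}, the part of the diameter in $B_n(y^M)$ has harmonic measure at most $y^2/(\pi h) \leq y$. It follows that
 $$
  u(z_0) \leq \log(2y^{-M}) + C N^2 \frac{y}{r} \leq \log(3 y^{-M}).
 $$
 Together with \eqref{eq:plower}, this gives $\|T(z_0)^{-1}\| \leq 3 y^{-M}/r \leq y^{-M-1}$.
\end{proof}

\subsection{Ensuring (iii) at the next scale}

\begin{lemma}\label{lem:count}
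 Assume (i) and (ii) at scale $N$. Then for $0 < h \leq h_N$
 $$
  \frac{Z_{2N}(w_{2N},h)}{2N} \leq (1 + N^{-1/4}) \frac{Z_N(w_N,h_N)}{N}.
 $$
\end{lemma}

\begin{proof}
 Write $F_n = F_n(w_N,\cdot)$ and $Z_n = Z_n(w_N,h_N)$. We start from the identity
 \be\label{eq:identity}
  F_{n+2}(z) F_n(z + \alpha) - F_{n+1}(z) F_{n+1}(z + \alpha) = w_N(z + \alpha)\, w_N(z + (n+2)\alpha).
 \ee
 To prove it, let $a$ and $a'$ be the row and the column vector in \eqref{eq:Ftransfer}. Then
 $$
  \begin{pmatrix} F_{n+2}(z) & F_{n+1}(z+\alpha) \\ F_{n+1}(z) & F_n(z+\alpha) \end{pmatrix}
  = \begin{pmatrix} a R_{n+2} \\ a \end{pmatrix} \big(R_{n+1} \cdots R_2\big) \begin{pmatrix} R_1 a' & a' \end{pmatrix}.
 $$
 The three factors have determinants $i w_N(z + (n+2)\alpha)$, $1$, and $-i w_N(z + \alpha)$.

 Let $n_0 = \lceil N^{3/4} \rceil$ and $n_0 \leq n \leq 2N - 2$. On $|\im z| = h_N$, the right side of \eqref{eq:identity} is bounded by $C$. By (ii) and Lemma~\ref{lem:lower}, we have $|F_{n+1}(z) F_{n+1}(z+\alpha)| \geq \E^{\gamma n}$ there. Translation by $\alpha$ preserves the annulus, so Rouch\'e's theorem gives
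 $$
  Z_{n+2} + Z_n = 2 Z_{n+1}.
 $$
 Thus $Z_n$ is an affine function of $n$ for $n_0 \leq n \leq 2N$. Since $Z_{n_0} \geq 0$, we obtain
 $$
  Z_{2N} = Z_N + N \frac{Z_N - Z_{n_0}}{N - n_0} \leq 2 (1 + N^{-1/4}) Z_N.
 $$

 By (ii) and \eqref{eq:approx}, the matrices $T_{2N}(w_N + t(w_{2N} - w_N), z)$ are invertible for $0 \leq t \leq 1$ and $|\im z| = h_N$. The argument principle gives $Z_{2N}(w_{2N},h_N) = Z_{2N}$. Lowering the height cannot increase the number of zeros.
\end{proof}

Note that $2y_{2N} \leq y_N$. So if (ii) also holds at scale $2N$, the lemma applies with $h = h_{2N}$.

\subsection{Ensuring (i) at the next scale}

The point of the following lemma is that the exponent in its conclusion does not involve $s$.

\begin{lemma}\label{lem:improve}
 Assume (i), (ii), and (iii) at scale $N$. Then
 $$
  \nu_w([-\eta,\eta]) \leq \eta^{1/(17\Omega)} \quad \text{for } y^{6M} \leq \eta \leq y^{4M}.
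 $$
\end{lemma}

\begin{proof}
 Write $h = h_N$ and $T(z) = T_N(w_N,z)$. Let $\zeta$ run over the zeros of $\det T$ in the annulus $|\im z| < h$. There are at most $\Omega N$ of them. The functions
 $$
  \beta_\zeta(z) = \frac{\sin \pi(z - \zeta)}{\sin \pi (z - \zeta + 4ih)}
 $$
 are $1$-periodic and holomorphic near the closed annulus. From the formula $|\sin z|^2 = \sin^2(\re z) + \sinh^2(\im z)$, we see that $|\beta_\zeta| \leq 1$ there, and that for real $t$
 $$
  \frac{1}{|\beta_\zeta(t)|} \leq 1 + \frac{20 y}{d_\zeta(t)}, \qquad d_\zeta(t) = \dist(t - \re\zeta, \Z).
 $$
 The function $T^{-1} \prod_\zeta \beta_\zeta$ is holomorphic in the annulus. So (ii) and the maximum principle give
 \be\label{eq:inside}
  \|T(t)^{-1}\| \leq y^{-M-1} \prod_\zeta \left(1 + \frac{20 y}{d_\zeta(t)}\right), \qquad t \in \T.
 \ee

 Let $\rho = \eta^{1/(16\Omega)}$. Let $X$ be the set of $x \in \T$ such that $d_\zeta(x - j\alpha) < \rho$ for some $\zeta$ and some $1 \leq j \leq N$. Then $|X| \leq 2\Omega N^2 \rho$.

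 Fix $x \notin X$. There are at least $N/4$ integers $j \in [N/3, 2N/3]$, and by \eqref{eq:dioph} the arcs of radius $\sqrt{y}$ around the points $x - j\alpha$ are disjoint. So we can choose such a $j$ for which $t = x - j\alpha$ satisfies $d_\zeta(t) < \sqrt{y}$ for at most $4\Omega$ zeros. Each of these contributes a factor at most $1/\rho$ to \eqref{eq:inside}. The other zeros together contribute at most $(1 + 20\sqrt{y})^{\Omega N} \leq 2$. Since $y^{-M-1} \leq \eta^{-1/2}$, we arrive at
 \be\label{eq:resolvent}
  \|T(t)^{-1}\| \leq 2 \eta^{-3/4} \leq y^{-6M}.
 \ee
 Lemma~\ref{lem:lower} now shows that $|\det T(t)| \geq \E^{(\gamma - \eps)N}$.

 Let $\psi = T(t)^{-1} \delta_j$. By Cramer's rule, $|\psi(1) \det T(t)|$ and $|\psi(N) \det T(t)|$ are the absolute values of the principal minors of $T(t)$ on $\{j+1,\dots,N\}$ and on $\{1,\dots,j-1\}$. As in \eqref{eq:Ftransfer}, each of these is at most twice the norm of a transfer matrix of $w_N$ of length at most $2N/3$. By \eqref{eq:upper} and $\eps = \gamma/20$,
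 $$
  |\psi(1)| + |\psi(N)| \leq C \E^{\frac23 (\gamma + \eps) N - (\gamma - \eps) N} = C \E^{-\gamma N/4}.
 $$
 As in \eqref{eq:extend}, and because $\|w - w_N\|_\infty \leq \eta$, we get
 $$
  \|H_{w,t}\psi - \delta_j\| \leq \eta \|\psi\| + C \E^{-\gamma N/4}.
 $$
 Let $\chi$ be the indicator function of $[-\eta,\eta]$. Using covariance, \eqref{eq:resolvent}, and $\eta \geq \E^{-C\sqrt{N}}$, we conclude that
 $$
  \|\chi(H_{w,x}) \delta_0\| = \|\chi(H_{w,t}) \delta_j\| \leq 2\eta\|\psi\| + C\E^{-\gamma N/4} \leq 5 \eta^{1/4}.
 $$
 Integration over $x \in \T$ gives
 $$
  \nu_w([-\eta,\eta]) \leq 2\Omega N^2 \eta^{1/(16\Omega)} + 25 \eta^{1/2}.
 $$
 Since $\eta \leq \E^{-\sqrt{N}}$, the right side is at most $\eta^{1/(17\Omega)}$ for large $N$.
\end{proof}

We have $y_{2N}^{4M} = y_N^{4\sqrt{2} M} \geq y_N^{6M}$. Hence, if $s \leq 1/(17\Omega)$, then properties (i), (ii), and (iii) at scale $N$ imply (i) at scale $2N$.

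\subsection{Choice of the parameters and of the initial scale}\label{sub:initial}

Let $K = 2C_0$. From now on, $N$ runs over powers of $2$.

We first determine $\Omega$ from $v$ alone. Apply the previous subsections with $s = s_0$ and $w = v$, and let $M_0 = \lceil 8/s_0 \rceil$. By \eqref{eq:pointwise}, property (i) holds at every scale. For all large $N$, Proposition~\ref{prop:height} then provides heights $h_N^0 \geq r_N^{M_0+2}$ as in (ii). In particular, $F_N(v_N,\cdot)$ has no zeros on $|\im z| = h_N^0$. The product of the numbers $1 + N^{-1/4}$ over all powers of $2$ converges. So by Lemma~\ref{lem:count}, there is $\Omega \geq 1$ such that
\be\label{eq:omega}
 Z_N(v_N, h_N^0) \leq \frac{\Omega}{2} N \quad \text{for all large } N.
\ee

Now we set
$$
 s = \min\left(\frac{s_0}{2}, \frac{1}{17\Omega}\right),
$$
and let $M$, $k$, $\delta_0$, and $y_N$ correspond to this value. The lengths $r_N$ and the truncations $v_N$ do not depend on $s$. Since $M > M_0$, we have $2y_N \leq h_N^0$ for large $N$. Choose a power of two $N_0$ such that, for $N \geq N_0$, this inequality, \eqref{eq:omega}, and all the preceding results hold, and such that
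\be\label{eq:product}
 \prod_{l \geq 0} \big(1 + (2^l N_0)^{-1/4}\big) \leq 2.
\ee
Next choose $0 < \delta \leq \min(\delta_0, y_{N_0}^{4M})$ so small that $\|w - v\|_{C^k} < \delta$ implies
\be\label{eq:start}
 Z_{N_0}(w_{N_0}, h_{N_0}^0) = Z_{N_0}(v_{N_0}, h_{N_0}^0).
\ee
This is possible by Rouch\'e's theorem, since $w_{N_0}$ involves only finitely many Fourier coefficients of $w$.

Let $\|w - v\|_{C^k} < \delta$. For $\delta \leq \eta \leq 1$, \eqref{eq:minmax} and \eqref{eq:pointwise} give
$$
 \nu_w([-\eta,\eta]) \leq C_0 (2\eta)^{s_0} \leq K \eta^s,
$$
and for $\eta \geq 1$ the bound $K\eta^s$ is trivial. So (i) holds at scale $N_0$. Proposition~\ref{prop:height} gives (ii), with $h_{N_0} \leq h_{N_0}^0$. By \eqref{eq:omega} and \eqref{eq:start},
$$
 Z_{N_0}(w_{N_0}, h_{N_0}) \leq \frac{\Omega}{2} N_0.
$$

Suppose now that (i) and (ii) hold at the scales $N_0, 2N_0, \dots, N$. The last inequality, Lemma~\ref{lem:count}, and \eqref{eq:product} give (iii) at scale $N$. Lemma~\ref{lem:improve} then gives (i) at scale $2N$, and Proposition~\ref{prop:height} gives (ii) at scale $2N$. By induction, all three properties hold at every scale, and Theorem~\ref{thm:stab} is proved. \qed

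\end{document}
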